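\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\mathring{\epsilon}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}

\begin{document}
\title[Global stability of planar rarefaction waves]{Global nonlinear stability of planar rarefaction waves and Lax's alternative in several space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In one space dimension, Lax showed that a genuinely nonlinear simple wave breaks if it is compressive somewhere and lives forever otherwise. Speck, Holzegel, Luk and Wong proved that the breaking survives perturbations without symmetry. We prove the corresponding result for the second half of the alternative. For symmetrizable hyperbolic systems in any dimension, a strictly expanding plane wave of the fastest family is globally and asymptotically stable in the region determined by the data on a half-space, provided that the wave speed depends on the direction with nonzero curvature. The wave may have any amplitude. The perturbations need not decay or be periodic in the transverse variables, and they need only the integer Sobolev regularity of the classical local theory. The result covers the compressible Euler equations with vorticity and entropy. For transversally periodic data, the solution becomes one-dimensional at a polynomial rate limited only by its smoothness. The proof uses no dispersion and no eikonal function. We also show that for an ideal gas, the blowup of compressive waves is stable in $H^s$ for every $s>d/2+1$.
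\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Lax's article \cite{Lax} reduces the fate of a genuinely nonlinear simple wave in one space dimension to a sign. Let $w_0$ be the initial characteristic speed. If $w_0'$ is negative somewhere, then the gradient blows up at time $-1/\min w_0'$. If $w_0'$ is positive, then the wave exists for all time and spreads into a rarefaction fan.

Speck, Holzegel, Luk and Wong \cite{SHLW} proved that the first half of this alternative is stable under perturbations that break the symmetry, for two classes of quasilinear wave equations on $\R\times\T$. They work in the region determined by the data to the right of a line, on a time interval comparable to the blowup time. Since plane waves do not disperse, they found no mechanism that could control the solution for longer times \cite[Subsect.~1.5]{SHLW}.

In this article we exhibit such a mechanism for expanding waves, and we use it to prove that the second half of Lax's alternative is stable as well. We study the Cauchy problem for symmetrizable hyperbolic systems
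\begin{equation}\label{E:SYSTEM}
\partial_tU+\sum_{j=1}^dA_j(U)\partial_jU=0,\qquad d\geq2 .
\end{equation}
We write $x=x^1$ and $y=(x^2,\dots,x^d)$. A \emph{simple plane wave} is a solution of the form
\begin{equation}\label{E:SIMPLE}
\bar U=R(w(t,x)),\qquad \partial_tw+w\partial_xw=0,\qquad w(0,x)=w_0(x),
\end{equation}
where $R$ is a rarefaction curve parametrized by the characteristic speed. Throughout, $R$ belongs to the fastest family. Both classes of equations in \cite{SHLW} fit into this framework, and so do the compressible Euler equations; see Appendix~\ref{A:EXAMPLES}.

\subsection{Summary of the main results}

The precise statements are Theorems~\ref{T:MAIN} and \ref{T:BLOWUP}.

\begin{quote}
\textbf{Rough statement of the main theorem.}
Assume the structural conditions of Subsect.~\ref{SS:STRUCTURE}. Let $w_0'>0$ on $[q_0,\infty)$, with a regular tail such as that of $\tanh$ or $\arctan$. Fix an integer $N>d/2+1$ and small numbers $\delta,\sigma>0$. Perturb the data of $\bar U$ on $\{x\geq q_0\}$ by a function of small size $\eps$ in $H^N$, where the norm is weighted as $x\to\infty$ and uniformly local in $y$. Then the solution exists for all $t\geq0$ in the region
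\[
x\geq q_0+\sigma+t\,w_0(q_0+\sigma),
\]
and in this region
\[
|U-\bar U|+(1+t)|\nabla(U-\bar U)|\leq C\eps(1+t)^{-1+\delta}.
\]
If the perturbation is periodic in $y$, then $U$ differs from its $y$-average by $O(\eps\,t^{-N-1/2+\delta})$ in $H^N$.
\end{quote}

\begin{quote}
\textbf{Rough statement of the complementary result.}
For the Euler equations of an ideal gas on $\R\times\T^{d-1}$, let $\min w_0'<0$. Then every solution whose data are close to those of $\bar U$ in $H^s$, $s>d/2+1$, blows up at a time close to $-1/\min w_0'$.
\end{quote}

\begin{remark}[\textbf{The region}]
The left boundary is a characteristic hyperplane of $\bar U$. Up to the arbitrarily small margin $\sigma$, our region is the domain of determinacy of the half-space $\{x\geq q_0\}$, which is the kind of region studied in \cite{SHLW}. By moving $q_0$ to the left, one captures as much of the fan as one wishes. No theorem of this type can hold in all of spacetime. If the gas behind the fan is in a constant state, then an arbitrarily small left-going plane wave placed there breaks in finite time.

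If $w_0(q_0+\sigma)\leq0$, then the region contains a fixed half-space for all time. For the Euler equations, this gives global smooth flows in a half-space with supersonic outflow. They have vorticity, variable entropy and density bounded away from zero, and they may be at rest at $x=+\infty$.
\end{remark}

\begin{remark}[\textbf{Sharpness}]
Strict expansion is necessary. If $w_0'$ vanishes at a point, then an arbitrarily small plane perturbation makes $w_0'$ negative there, and the wave breaks. The decay rate is optimal up to $\delta$, because a translation of the fan changes it by $\eps/t$.
\end{remark}

\begin{remark}[\textbf{On the number of derivatives}]
The proof in \cite{SHLW} uses $19$ derivatives, and its authors ask whether such a count is intrinsic to shock formation. Theorem~\ref{T:BLOWUP} shows that for an ideal gas, the stability of blowup and of the blowup time needs no more regularity than the classical local theory. To the left of the breaking characteristic, the upper bound on the lifespan needs smallness only in $L^\infty$.
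\end{remark}

\begin{remark}[\textbf{What we do not prove}]
Theorem~\ref{T:BLOWUP} gives no description of the singularity, in contrast to \cite{SHLW}. We do not describe the long-time dynamics near borderline waves, for which $\min w_0'=0$. We also do not treat families of intermediate speed.
\end{remark}

\subsection{Overview of the analysis}

Let $q$ label the characteristics $x=q+tw_0(q)$, and let $\mu=1+tw_0'(q)$ be their inverse foliation density. In \cite{SHLW}, $\mu$ tends to zero. Here it grows linearly. The gradient of $\bar U$ has size $1/t$, so the standard $H^N$ estimate for $V=U-\bar U$ loses a factor $t^{CN}$.

For Burgers' equation there is no such loss. The linearized equation $\partial_tV+\partial_x(wV)=0$ transports $\mu V$ along characteristics. Each $x$-derivative therefore gains a factor $\mu^{-1}$, and the natural energy is $\int\mu^{2k+1}|\partial_x^kV|^2$. For a system in several dimensions there are two obstacles. The other wave families do not enjoy this gain. Moreover, $\partial_y$ commutes with the background, so it seems that transverse derivatives cannot gain anything.

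Both obstacles disappear because the relevant waves leave the region. A wave of a slower family crosses the characteristics at a definite speed. A wave of the fastest family with frequency $(\xi,\eta)$ falls behind them at a speed comparable to $|\eta|^2/|\xi|^2$. The expansion makes $\xi$ decay like $1/t$ and leaves $\eta$ unchanged. Hence every oblique wave turns and exits through the left boundary.

We turn this picture into an estimate in three steps.
\begin{enumerate}
\item We weight the energy by a large power of an increasing function of $q$. This damps the components of $\nabla^kV$ that are transversal to the fastest eigenvector $r$, at the rate $K/t$ with $K$ as large as we like.
\item We commute with \emph{all spacetime derivatives}. The equation then imposes algebraic relations on the array $\nabla^kV$. Together with the curvature assumption, these relations show that only one direction in the space of arrays is left undamped, the one generated by $\partial_x^k$ and $r$.
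\item In that direction the system behaves exactly like Burgers' equation. Every other commutator term is absorbed by the damping; see Lemma~\ref{L:KEY}.
\end{enumerate}
Thus every derivative, including $\partial_y$, gains a full power of $\mu$. The nonlinear terms are then integrable in time.

\subsection{Comparison with previous work}

\subsubsection{Multidimensional rarefaction waves}
After Majda's construction of shock fronts \cite{Maj83}, Alinhac \cite{Ali89} constructed multidimensional centered rarefaction waves by a Nash--Moser scheme. Luo and Yu \cite{LY} proved the stability of planar centered waves for the 2D isentropic Euler equations without loss of derivatives. These results are local in time, and their difficulty is the singular initial time, which we do not address. See \cite{HH,JL1,JL2} for further recent work on such waves. Chen--Chen \cite{CC} and Feireisl--Kreml \cite{FK} obtained $L^2$ stability and uniqueness results within classes of weak solutions. These do not give existence or regularity. With viscosity, the long-time stability of planar rarefaction waves is known; see for example \cite{Xin,LWW}. To our knowledge, Theorem~\ref{T:MAIN} is the first proof of global-in-time existence and asymptotic stability near a planar rarefaction wave for the inviscid Euler equations without symmetry.

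\subsubsection{Global solutions driven by expansion}
Serre \cite{Ser} and Grassin \cite{Gra} constructed global flows of small density that expand in every direction. Wang \cite{Wang} proved global existence in an exterior region for rarefactive irrotational flows in $\R^3$. Abbrescia, Speck and Yu \cite{ASY} proved global existence for small radial data with a signed tail. The last two results rely on three-dimensional dispersion. Our wave expands in one direction only and does not disperse.

\subsubsection{Blowup}
Building on Christodoulou's monograph \cite{Chr} and on \cite{SHLW}, Luk and Speck \cite{LS1,LS2} treated nearly plane waves with vorticity and entropy. See also \cite{BSV,SV,AS}, and \cite{KWYY} for general small irrotational data in $\R^3$. These works describe the singularity and need many derivatives. Sideris \cite{Sid} proved blowup by a convexity argument for averaged quantities, which does not identify the blowup time.

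\subsubsection{Sources of the ideas}
Our weight in $q$ is a strong version of Alinhac's ghost weight \cite{Ali01}. A gain from each derivative on an expanding background appears in \cite{Ser,Gra}, and it resembles the red-shift commutation of \cite{DR}. Assumption (H2) below plays the role that the Shizuta--Kawashima condition \cite{SK} plays for partially dissipative systems. The proof of Theorem~\ref{T:BLOWUP} combines the convexity idea of \cite{Sid} with the integration over characteristic triangles familiar from scalar conservation laws \cite{Daf}.

\section{Geometric Setup}

\subsection{Notational conventions}
We put $\partial_0=\partial_t$ and $A_0=\mathrm{Id}$. The array $\nabla^kV=(\partial_{i_1}\cdots\partial_{i_k}V)$ contains all spacetime derivatives of order $k$, with $0\leq i_l\leq d$. Matrices act on each entry of an array. The bracket $\langle\cdot,\cdot\rangle$ is the Euclidean inner product, summed over all entries. We write $f\approx g$ if $cg\leq f\leq Cg$. The constants $c,C>0$ may depend on the system, on $w_0$, and on the parameters $N,\delta,\sigma,K$ below. They never depend on time or on the size of the perturbation.

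\subsection{The structure of the equations}\label{SS:STRUCTURE}
The matrices $A_j$ are smooth on an open set $\mathcal O\subset\R^n$. There is a smooth, symmetric, positive definite matrix $M(U)$ such that every $M(U)A_j(U)$ is symmetric. Let $I$ be a compact interval, let $R:I\to\mathcal O$ be smooth, and put $r=R'(w)$. We assume the following for all $w\in I$.
\begin{itemize}
\item[(H1)] The number $w$ is the largest eigenvalue of $A_1(R(w))$. It is simple, and $r\neq0$ is an eigenvector.
\item[(H2)] If $\eta\in\R^{d-1}$ is nonzero, then $\sum_{j\geq2}\eta_jA_j(R(w))\,r$ is not a multiple of $r$.
\end{itemize}
Assumption (H1) says that the fastest family is simple and genuinely nonlinear along its integral curve $R$. By second-order perturbation theory, (H2) says that the largest eigenvalue of $A_1+\sum_{j\geq2}\eta_jA_j$ has positive definite Hessian at $\eta=0$. We write $\lambda(U)$ for the largest eigenvalue of $A_1(U)$. It is smooth near $R(I)$.

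\subsection{The background wave and its inverse foliation density}
Let $w_0$ be a smooth nondecreasing function on $\R$ that is constant near $-\infty$ and takes values in a compact subset of the interior of $I$. Put $a=w_0'$. We assume that
\begin{equation}\label{E:PROFILE}
a>0\ \text{ and }\ |a^{(k)}|\leq C_k\,a\ \text{ on }[q_0,\infty)\text{ for all }k,\qquad a'(q)\leq0\ \text{ for large }q .
\end{equation}
Only the values of $w_0$ on $[q_0,\infty)$ matter. The solution of \eqref{E:SIMPLE} is $w=w_0(q)$, where $q(t,x)$ is defined by $x=q+tw_0(q)$. We regard $a=a(q)$ as a function on spacetime, and we set
\[
\mu=1+ta,\qquad \theta=\partial_xw=\frac a\mu,\qquad L=\partial_t+w\partial_x,\qquad \nu=(-w,1,0,\dots,0)\in\R^{1+d}.
\]
Then
\begin{equation}\label{E:BASIC}
Lq=0,\qquad L\mu=\theta\mu,\qquad \partial_xq=\mu^{-1},\qquad \nabla\bar U=\theta\,\nu\otimes r .
\end{equation}

\begin{lemma}\label{L:BACKGROUND}
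On $\{q\geq q_0\}$ the following hold.
\begin{enumerate}
\item We have $a\leq C$ and $1+t\leq C\mu/a$. At fixed $t$, the functions $a$ and $\mu$ vary by a bounded factor on any $q$-interval of length $1$.
\item For $j\geq1$ we have $|\nabla^j\bar U|\leq C_j\,a\,\mu^{-j}$.
\item There is a function $\varphi(q)$ such that $e^\varphi\approx1/a$ and $a+|a'|/a\leq\varphi'\leq C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (1) follows from \eqref{E:PROFILE} and $|\partial_q\mu|/\mu\leq|a'|/a$.

For (2), note that in the coordinates $(t,q)$ the Cartesian derivatives are $\mu^{-1}\partial_q$ and $L-w_0\mu^{-1}\partial_q$. By induction, each entry of $\nabla^jw$ is a finite sum of terms $\mu^{-j}a^{(i)}P$. Here $P$ is a polynomial in the bounded quantities $w_0$, $a^{(l)}$ and $ta^{(l)}/\mu$. The chain rule gives (2).

For (3), take $\varphi=-\log a+Bw_0$, so that $\varphi'=-a'/a+Ba$. The lower bound holds where $a'\leq0$ if $B\geq1$. It holds on the remaining bounded interval if $B$ is large.
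\end{proof}

\subsection{The spacetime region}
Fix $0<\sigma\leq1$ and define
\[
\beta(t)=q_0+\sigma\big(1-(1+t)^{-1/2}\big),\qquad \Omega=\{t\geq0,\ q\geq\beta(t)\}.
\]
Let $\Sigma_t$ be the slice of $\Omega$ at time $t$. Then $\Sigma_0=\{x\geq q_0\}$ and $\Omega\supset\{q\geq q_0+\sigma\}$. The left boundary of $\Omega$ is the graph $x=b(t)=\beta+tw_0(\beta)$. Along it $\mu\approx1+t$, and hence
\begin{equation}\label{E:BOUNDARYSPEED}
b'-w=\mu\beta'\geq c\,\mu^{-1/2}.
\end{equation}

\section{The Structure of the Terms in the Commuted Equations}

Fix an integer $N>d/2+1$. The difference $V=U-\bar U$ satisfies
\begin{equation}\label{E:V}
\sum_{j=0}^dA_j(U)\partial_jV=-\theta\,\big(A_1(U)-A_1(\bar U)\big)r .
\end{equation}
In this section, a matrix written without an argument is evaluated at $R(w)$, and a prime on it denotes $d/dw$. For an array $W=(W_{i_1\dots i_k})$ of vectors that is symmetric in its indices, we define
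\begin{align*}
(\cB_kW)_{i_1\dots i_k}&=\sum_{l=1}^k\nu_{i_l}\sum_{j=1}^dA_j'\,W_{i_1\dots i_{l-1}\,j\,i_{l+1}\dots i_k}+\big(dA_1\cdot W_{i_1\dots i_k}\big)r,\\
(\cD_kW)_{i_2\dots i_k}&=\sum_{j=0}^dA_jW_{j\,i_2\dots i_k},\qquad \cD_0=0 .
\end{align*}
Here $dA_1\cdot v$ is the derivative of $A_1$ in the direction $v$. To describe the error terms, we put
\[
\ell_k=\sum_{j=0}^k\mu^j|\nabla^jV|,\qquad \ell_{-1}=0,\qquad \cN=\sum\prod_{i=1}^l\mu^{j_i}|\nabla^{j_i}V| .
\]
The last sum is over $2\leq l\leq N+2$ and over $0\leq j_i\leq N$ with $\sum_ij_i\leq N+1$.

\subsection{The commuted equations}

\begin{lemma}\label{L:COMMUTED}
Let $U$ be a smooth solution with $|V|$ sufficiently small. Let $0\leq k\leq N$ and $W=\nabla^kV$. Then on $\{q\geq q_0\}$,
\begin{equation}\label{E:COMMUTED}
\sum_{j=0}^dA_j(U)\partial_jW=-\theta\,\cB_kW+F_k,
\end{equation}
where
\begin{equation}\label{E:ERRORS}
\theta^{-1}|F_k|+|\cD_kW|\leq C\mu^{-k}\big(\ell_{k-1}+a^{-1}\cN\big).
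\end{equation}
\end{lemma}

\begin{proof}
Apply $\nabla^k$ to \eqref{E:V}, and keep the principal term whole on the left. Expand the other terms by the chain rule and by Taylor's formula in $V$ around $\bar U$. Each resulting term carries $k+1$ derivatives in total, counting the one in $\theta r=\partial_x\bar U$. At most $k$ of them fall on any one factor $V$.

By Lemma~\ref{L:BACKGROUND}, the terms with two or more factors $V$ are $O(\mu^{-k-1}\cN)$. Consider the terms that are linear in $V$. By \eqref{E:BASIC}, those with $k$ derivatives on $V$ add up to $-\theta\cB_kW$. The others have $j<k$ derivatives on $V$ and $k+1-j$ derivatives on $\bar U$, so they are $O(a\mu^{-k-1}\ell_{k-1})$. This proves the bound for $F_k$.

For $k\geq1$, equation \eqref{E:COMMUTED} at order $k-1$ gives
\[
\cD_kW=-\sum_j\big(A_j(U)-A_j(\bar U)\big)\partial_j\nabla^{k-1}V-\theta\,\cB_{k-1}\nabla^{k-1}V+F_{k-1}.
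\]
The first term is $O(\mu^{-k}\cN)$. The other two are $O(\mu^{-k}(a\ell_{k-1}+\cN))$. Since $a\leq C$, the bound for $\cD_kW$ follows.
\end{proof}

\subsection{The key algebraic inequality}
We define two quadratic forms on symmetric arrays:
\begin{align*}
\cP(W)&=\langle M(w-A_1)W,W\rangle,\\
\cQ_k(W)&=\big\langle\big((MA_1)'-wM'\big)W,W\big\rangle-2\langle M\cB_kW,W\rangle .
\end{align*}
By (H1), we have $\cP\geq0$. Moreover $\cP(W)=0$ if and only if every entry of $W$ is a multiple of $r$. The form $\cP$ will be the damping produced by the weight. The form $\cQ_k$ collects all remaining top-order terms of the energy identity that are quadratic in $V$.

\begin{lemma}[\textbf{Only one direction is undamped}]\label{L:KEY}
For every $\delta>0$ there is $\Lambda>0$ such that
\begin{equation}\label{E:KEY}
\cQ_k(W)\leq-(2k+1-\delta)\langle MW,W\rangle+\Lambda\big(\cP(W)+|\cD_kW|^2\big)
\end{equation}
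for all $0\leq k\leq N$, all $w\in I$ and all symmetric arrays $W$ of order $k$.
\end{lemma}

\begin{proof}
\emph{Step 1: if $\cP(W)=0$ and $\cD_kW=0$, then $W$ is a multiple of $\nu^{\otimes k}\otimes r$.}
We have $W=f\otimes r$ for a symmetric scalar array $f$. This settles the case $k=0$. For $k\geq1$, fix $i_2,\dots,i_k$ and put $\zeta_j=f_{j\,i_2\dots i_k}$. The equation $\cD_kW=0$ reads
\[
(\zeta_0+w\zeta_1)\,r+\sum_{j\geq2}\zeta_jA_jr=0 .
\]
By (H2), $\zeta_j=0$ for $j\geq2$. It follows that $\zeta_0=-w\zeta_1$, so $\zeta=\zeta_1\nu$. Thus $f_{j\,i_2\dots i_k}=\nu_jf_{1\,i_2\dots i_k}$. By symmetry, $f=f_{1\dots1}\,\nu^{\otimes k}$.

\emph{Step 2: for $W=\nu^{\otimes k}\otimes r$ we have $\cQ_k(W)=-(2k+1)\langle MW,W\rangle$.}
Differentiating $A_1r=wr$ gives $A_1'r+(A_1-w)r'=r$. The matrix $M(A_1-w)$ is symmetric and annihilates $r$. Hence
\[
\langle MA_1'r,r\rangle=\langle Mr,r\rangle .
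\]
Since $(MA_1)'-wM'=M'(A_1-w)+MA_1'$, the first term of $\cQ_k(W)$ equals $\langle MW,W\rangle$. Next, $\nu_1=1$ and $\nu_j=0$ for $j\geq2$, and $dA_1\cdot r=A_1'$. Therefore $\cB_kW=(k+1)\,\nu^{\otimes k}\otimes A_1'r$. The second term of $\cQ_k(W)$ equals $-2(k+1)\langle MW,W\rangle$.

\emph{Step 3.}
Suppose that \eqref{E:KEY} fails for a sequence $\Lambda_i\to\infty$, with $k$ fixed, $w_i\in I$ and $|W_i|=1$. A subsequence of $(w_i,W_i)$ converges. The limit satisfies $|W|=1$, $\cP(W)=0$, $\cD_kW=0$ and $\cQ_k(W)\geq-(2k+1-\delta)\langle MW,W\rangle$. This contradicts Steps 1 and 2.
\end{proof}

\section{Norms, Initial Data, and Bootstrap Assumptions}

Fix $0<\delta<1/2$, take $\Lambda$ from Lemma~\ref{L:KEY}, and fix any
\begin{equation}\label{E:K}
K\geq K_0:=\max\{\Lambda,\ 2N+d\}.
\end{equation}

\subsection{Assumptions on the initial data}
We measure $V_0=V|_{t=0}$ by
\begin{equation}\label{E:DATA}
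\eps=\sup_{y_0\in\R^{d-1}}\ \sum_{|\alpha|\leq N}\big\|a^{-K}\partial_{x,y}^\alpha V_0\big\|_{L^2([q_0,\infty)\times B_1(y_0))}.
\end{equation}
Let $\eps_2\in[0,\infty]$ be the same sum with $B_1(y_0)$ replaced by $\R^{d-1}$.

\subsection{Scale-invariant local norms}
A \emph{box} at time $t$ is a set
\[
Q=\{\beta(t)+i\leq q\leq\beta(t)+i+1\}\times Q'\subset\Sigma_t,\qquad i=0,1,2,\dots,
\]
where $Q'\subset\R^{d-1}$ is any cube of side $\mu_Q$. Here $\mu_Q$ and $a_Q$ are the values of $\mu$ and $a$ at $q=\beta(t)+i$. By Lemma~\ref{L:BACKGROUND}, all sides of $Q$ have length $\approx\mu_Q$. On $Q$ we have $\mu\approx\mu_Q$ and $a\approx a_Q$. Each slice $\Sigma_t$ can be tiled by boxes. We define
\[
[V]_Q=\Big(\frac1{|Q|}\int_Q\ell_N^2\Big)^{1/2}.
\]

\begin{lemma}\label{L:SOBOLEV}
We have $\sup_Q\mu^k|\nabla^kV|\leq C[V]_Q$ for $k<N-d/2$, in particular for $k=0,1$. If $[V]_Q\leq1$, then
\begin{equation}\label{E:PRODUCT}
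\int_Q\cN^2\leq C[V]_Q^2\int_Q\ell_N^2 .
\end{equation}
\end{lemma}

\begin{proof}
Rescale space and time by $\mu_Q$, so that all sides of $Q$ are $\approx1$. Then $\|\nabla^jV\|_{H^{N-j}(Q)}\leq C[V]_Q$ for $j\leq N$. The first claim is the Sobolev inequality.

Put $s=N-1>d/2$. For $0\leq e\leq s$ we have $H^{s-e}(Q)\subset L^{2s/e}(Q)$. Consider a product in $\cN$ and put $e_i=\max\{j_i-1,0\}$. Then $\sum_ie_i\leq s$: this follows from $\sum_ij_i\leq N+1$ if two of the $j_i$ are positive, and from $j_i\leq N$ otherwise. Also $s-e_i\leq N-j_i$. By H\"older's inequality, the product has $L^2(Q)$ norm at most $C[V]_Q^l\leq C[V]_Q^2$.
\end{proof}

At $t=0$ we can solve \eqref{E:V} for the time derivatives, one order at a time. The same product estimate then shows that for small $\eps$,
\begin{equation}\label{E:INITIAL}
[V]_Q\leq C\|V_0\|_{H^N(Q)}\qquad\text{for every box }Q\subset\Sigma_0 .
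\end{equation}

\subsection{Bootstrap assumptions}\label{SS:BOOT}
Let $U$ be a smooth solution on $\Omega\cap\{t\leq T\}$ such that $V$ has bounded support. We assume that for every box at every time $t\leq T$,
\begin{equation}\tag{BA}\label{E:BA}
[V]_Q\leq\varepsilon\,a_Q\,\mu_Q^{-1/2}.
\end{equation}
The number $\varepsilon$ is small relative to the parameters fixed so far, including $K$. By Lemma~\ref{L:SOBOLEV},
\begin{equation}\label{E:LINFTY}
|V|+\mu|\nabla V|\leq C\varepsilon\,a\,\mu^{-1/2}.
\end{equation}
Since $\lambda(U)\leq w+C|V|$, we deduce from \eqref{E:BOUNDARYSPEED} that for small $\varepsilon$,
\begin{equation}\label{E:OUTFLOW}
\lambda(U)<b'(t)\qquad\text{on the left boundary of }\Omega .
\end{equation}
So all characteristics leave $\Omega$ through this boundary.

\section{Energy Estimates}

Throughout this section we make the assumptions of Subsect.~\ref{SS:BOOT}. Our basic weight is
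\[
m=e^{2K\varphi(q)}\mu^{1-2\delta}\approx a^{-2K}\mu^{1-2\delta}.
\]
For a constant $\tau\in(0,1)$ and $0\leq j\leq d$, we define the currents
\[
J_k^j=m\,\mu^{2k}\big\langle M(U)A_j(U)\nabla^kV,\nabla^kV\big\rangle,\qquad J^j=\sum_{k=0}^N\tau^kJ_k^j .
\]
Then $J^0\approx m\ell_N^2$ and $|J^j|\leq CJ^0$.

\subsection{Pointwise estimates for the error integrands}

\begin{proposition}\label{P:POINTWISE}
If $\tau$ and then $\varepsilon$ are chosen small enough, then
\begin{equation}\label{E:DIVJ}
\sum_{j=0}^d\partial_jJ^j\leq m\,\theta\,\big(-c\,\ell_N^2+Ca^{-2}\cN^2\big).
\end{equation}
\end{proposition}

\begin{proof}
Fix $k$, and put $W=\nabla^kV$ and $m_k=m\mu^{2k}$. By \eqref{E:BASIC},
\[
L\log m_k=(2k+1-2\delta)\,\theta,\qquad
\omega_k:=\partial_x\log m_k=\frac1\mu\Big(2K\varphi'+(2k+1-2\delta)\frac{ta'}\mu\Big).
\]
We have $|ta'/\mu|\leq|a'|/a\leq\varphi'$ and $K\geq2N+1$. Therefore
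\begin{equation}\label{E:OMEGA}
\Lambda\theta\leq\frac{K\varphi'}\mu\leq\omega_k\leq\frac C\mu .
\end{equation}
Since $\partial_t=L-w\partial_x$, equation \eqref{E:COMMUTED} yields the identity
\begin{align*}
m_k^{-1}\sum_j\partial_jJ_k^j
&=(2k+1-2\delta)\,\theta\,\langle M(U)W,W\rangle-\omega_k\big\langle M(U)(w-A_1(U))W,W\big\rangle\\
&\quad+\Big\langle\sum_j\partial_j\big(M(U)A_j(U)\big)W,W\Big\rangle+2\big\langle M(U)(-\theta\cB_kW+F_k),W\big\rangle .
\end{align*}
We now replace $U$ by $\bar U$ in the coefficients. By \eqref{E:LINFTY} and \eqref{E:OMEGA}, the error is at most
\[
C\big(\mu^{-1}|V|+|\nabla V|\big)|W|^2\leq C\varepsilon\,\theta\,|W|^2 .
\]
By \eqref{E:BASIC}, we have $\sum_j\partial_j(M(\bar U)A_j(\bar U))=\theta((MA_1)'-wM')$. Using also $\cP\geq0$ and \eqref{E:OMEGA}, we obtain
\[
\frac1{m_k\theta}\sum_j\partial_jJ_k^j\leq(2k+1-2\delta)\langle MW,W\rangle+\cQ_k(W)-\Lambda\cP(W)+C\varepsilon|W|^2+C\theta^{-1}|F_k||W| .
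\]
By Lemma~\ref{L:KEY}, the first three terms on the right add up to at most $-\delta\langle MW,W\rangle+\Lambda|\cD_kW|^2$. We insert \eqref{E:ERRORS}, apply Young's inequality, and take $\varepsilon$ small. This gives
\[
\sum_j\partial_jJ_k^j\leq m\theta\big(-c\,\mu^{2k}|\nabla^kV|^2+C\ell_{k-1}^2+Ca^{-2}\cN^2\big),
\]
with constants independent of $\tau$ and $\varepsilon$. Multiply by $\tau^k$ and sum over $k$. The term $\mu^{2j}|\nabla^jV|^2$ then has a coefficient of at most $-c\tau^j+C\tau^{j+1}$. This is negative for small $\tau$.
\end{proof}

\subsection{The main a priori estimate}
For $0\leq t_1\leq T$ and $y_0\in\R^{d-1}$, let
\[
\chi(y)=\exp\Big(-\sqrt{1+|y-y_0|^2/(1+t_1)^2}\Big).
\]

\begin{proposition}\label{P:ENERGY}
If $\varepsilon$ is small enough, then for all $t_1\leq T$ and all $y_0$,
\begin{align}
\int_{\Sigma_{t_1}}\chi\,m\,\ell_N^2&\leq C\eps^2(1+t_1)^{d-1},\label{E:ENERGYUL}\\
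\int_{\Sigma_{t_1}}m\,\ell_N^2&\leq C\eps_2^2 .\label{E:ENERGYL2}
\end{align}
Moreover, every box satisfies
\begin{equation}\label{E:IMPROVED}
[V]_Q\leq C\eps\,a_Q^{K-(d-1)/2}\,\mu_Q^{-1+\delta}.
\end{equation}
The constants do not depend on $T$ or $\varepsilon$.
\end{proposition}

\begin{proof}
Let $E(t)=\int_{\Sigma_t}\chi J^0$ for $t\leq t_1$. By the divergence theorem,
\[
E'=\int_{\Sigma_t}\chi\sum_j\partial_jJ^j+\int_{\Sigma_t}\sum_{j\geq2}(\partial_j\chi)J^j+\int_{x=b(t)}\chi\,(J^1-b'J^0)\,dy .
\]
The last integral is nonpositive by \eqref{E:OUTFLOW}. The second is at most $CE/(1+t_1)$.

To treat the first, we tile $\Sigma_t$ by boxes. Since $\mu_Q\leq C(1+t_1)$, the function $\chi m\theta$ varies by a bounded factor on each box. By \eqref{E:PRODUCT} and \eqref{E:BA},
\[
\int_Q\chi m\theta\,a^{-2}\cN^2\leq C\varepsilon^2\int_Q\chi m\theta\,\ell_N^2 .
\]
By \eqref{E:DIVJ}, the first integral is therefore nonpositive for small $\varepsilon$.

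Gronwall's inequality gives $E(t_1)\leq CE(0)$. By \eqref{E:INITIAL} and \eqref{E:DATA}, we have $E(0)\leq C\eps^2(1+t_1)^{d-1}$. This proves \eqref{E:ENERGYUL}. The same argument with $\chi=1$ proves \eqref{E:ENERGYL2}.

Finally, let $Q$ be a box at time $t_1$, and take $y_0$ to be the center of $Q'$. Then $\chi\geq c$ on $Q$, and $|Q|\approx\mu_Q^d$. From \eqref{E:ENERGYUL} and Lemma~\ref{L:BACKGROUND}(1) we get
\[
a_Q^{-2K}\mu_Q^{1-2\delta+d}\,[V]_Q^2\leq C\eps^2(1+t_1)^{d-1}\leq C\eps^2(\mu_Q/a_Q)^{d-1}.
\]
This is \eqref{E:IMPROVED}.
\end{proof}

\section{The Global Stability Theorem}

\subsection{Local existence, continuation and uniqueness}\label{SS:LOCAL}
We use the following standard facts about \eqref{E:SYSTEM}; see \cite{Kato,Maj84}. Let $s>d/2+1$.
\begin{itemize}
\item Let the data lie in the uniformly local space $H^s_{\mathrm{ul}}(\R^d)$, with values in a compact subset of $\mathcal O$. Then a solution exists for a time depending only on that subset and on the norm of the data. It is smooth if the data are, and it propagates at finite speed.
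\item Let a solution on a finite time interval have bounded derivatives of all orders and values in a compact subset of $\mathcal O$. Then data that are close to its data in $H^s$ launch a solution on the same interval, and this solution stays close in $H^s$.
\end{itemize}

We also use local uniqueness. If $U$ and $U^*$ are $C^1$ solutions, then
\[
\sum_jA_j(U)\partial_j(U^*-U)=-\sum_j\big(A_j(U^*)-A_j(U)\big)\partial_jU^* .
\]
On compact sets, the right side is $O(|U^*-U|)$. Consider a region $\{x\geq b(t)\}$ with $\lambda(U)\leq b'$ on its boundary, on which $U$ takes values in a compact subset of $\mathcal O$. The $L^2$ estimate on truncated cones shows that $U^*=U$ in this region if the two solutions have the same data there.

\subsection{The main theorem}

\begin{theorem}[\textbf{Global stability of planar rarefaction waves}]\label{T:MAIN}
Let $d\geq2$, and assume \textup{(H1)}, \textup{(H2)} and \eqref{E:PROFILE}. Let $N>d/2+1$ be an integer, let $0<\delta<1/2$ and $0<\sigma\leq1$, and let $K\geq K_0$ be as in \eqref{E:K}. There is $\epsilon_0>0$ with the following property. If the norm \eqref{E:DATA} of $V_0$ satisfies $\eps\leq\epsilon_0$, then \eqref{E:SYSTEM} has a unique $C^1$ solution $U$ on all of $\Omega$ with data $\bar U|_{t=0}+V_0$ on $\{x\geq q_0\}$. It has the following properties.
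\begin{enumerate}
\item \textbf{Asymptotic stability.} For $0\leq k<N-d/2$,
\[
|\nabla^k(U-\bar U)|\leq C\eps\,(1+t)^{-1-k+\delta}.
\]
\item \textbf{Localized perturbations.} If $\eps_2<\infty$, then for the same $k$,
\[
|\nabla^k(U-\bar U)|\leq C\eps_2\,(1+t)^{-\frac{d+1}2-k+\delta}.
\]
\item \textbf{Periodic perturbations.} Suppose that $V_0$ is periodic in $y$ with respect to a fixed lattice, on which $C$ may depend. Let $\hat U(t,x)$ be the $y$-average of $U$, and let $\Sigma_t^{\mathrm{per}}$ be one period of $\Sigma_t$. Then
\[
\|U-\hat U\|_{H^N(\Sigma_t^{\mathrm{per}})}\leq C\eps\,(1+t)^{-N-\frac12+\delta}.
\]
\item \textbf{The limiting plane wave.} In \textup{(3)}, suppose also that $V_0=0$ for $x\geq q_1$, where $q_1>q_0+2\sigma$, and allow $\epsilon_0$ and $C$ to depend on $q_1$ and the lattice. Then there is a continuous function $X$ on $I_1=[w_0(q_0+2\sigma),w_0(q_1)]$ such that $|X-w_0^{-1}|\leq C\eps$ and
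\[
\big|U\big(t,\,X(\omega)+t\omega,\,y\big)-R(\omega)\big|\leq C\eps\,(1+t)^{-N+\frac32+\delta}\qquad\text{for }\omega\in I_1 .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
\textbf{Global existence.}
Assume first that $V_0$ is smooth and has bounded support. Extend it to $\R^d$ with comparable $H^N_{\mathrm{ul}}$ norm, and solve for a short time. By \eqref{E:INITIAL}, the assumption \eqref{E:BA} holds strictly for a short time if $\epsilon_0$ is small relative to $\varepsilon$.

As long as \eqref{E:BA} holds, so does \eqref{E:IMPROVED}. We have $K-(d-1)/2\geq1$ and $\delta<1/2$. Hence for small $\epsilon_0$, \eqref{E:IMPROVED} implies \eqref{E:BA} with $\varepsilon/2$ in place of $\varepsilon$. It also bounds the $H^N_{\mathrm{ul}}(\Sigma_t)$ norm of $V$ on bounded time intervals. We can therefore extend $V(t)$ to $\R^d$ and solve again for a time that is bounded below on bounded time intervals. By \eqref{E:OUTFLOW} and local uniqueness, the restriction to $\Omega$ does not depend on the extension. The support of $V$ stays bounded on bounded time intervals. By continuity, the solution exists on all of $\Omega$ and satisfies Proposition~\ref{P:ENERGY} for all times.

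For general $V_0$, we cut off and mollify. Since $a$ varies by a bounded factor on unit intervals, this increases $\eps$ and $\eps_2$ by at most a constant factor. For the resulting solutions, $\nabla^jV$ is bounded in $L^\infty_{\mathrm{loc}}H^{N-j}_{\mathrm{loc}}$ for $j\leq N$. Since $N>d/2+1$, a subsequence converges in $C^1_{\mathrm{loc}}(\Omega)$. The limit is a solution that satisfies \eqref{E:OUTFLOW} and \eqref{E:ENERGYUL}--\eqref{E:IMPROVED}. It is unique by Subsect.~\ref{SS:LOCAL}.

\medskip
\textbf{Proof of (1) and (2).}
By \eqref{E:IMPROVED} and Lemma~\ref{L:SOBOLEV},
\[
|\nabla^kV|\leq C\eps\,a^{K-(d-1)/2}\mu^{-1-k+\delta}.
\]
Since $a\leq C$, $a/\mu\leq C/(1+t)$ and $K\geq2N+d$, this gives (1). In the same way, \eqref{E:ENERGYL2} gives $[V]_Q\leq C\eps_2\,a_Q^K\mu_Q^{-(d+1)/2+\delta}$, and (2) follows.

\medskip
\textbf{Proof of (3).}
By uniqueness, $U$ is periodic in $y$. The integral of $\chi$ against a nonnegative periodic function is comparable to $(1+t_1)^{d-1}$ times the integral of that function over one period. So \eqref{E:ENERGYUL} gives $\int_{\Sigma_t^{\mathrm{per}}}m\ell_N^2\leq C\eps^2$. Put $\kappa=N+\frac12-\delta$. Since $m\mu^{2N}\geq c(\mu/a)^{2\kappa}\geq c(1+t)^{2\kappa}$, we obtain
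\[
\|\nabla^NV\|_{L^2(\Sigma_t^{\mathrm{per}})}\leq C\eps(1+t)^{-\kappa}.
\]
The function $U-\hat U=V-\hat V$ has zero average in $y$, and so do its spatial derivatives. By Poincar\'e's inequality in $y$, each spatial derivative of order at most $N$ is bounded in $L^2$ by $C\|\nabla^NV\|_{L^2}$. This proves (3).

\medskip
\textbf{Proof of (4).}
By local uniqueness, $U=\bar U$ on $\{q\geq q_1\}$. We work on $\{\beta(t)\leq q\leq q_1\}$, where $a\approx1$ and $\mu\approx1+t$. Note that $N\geq3$, so $\kappa>3$. By \eqref{E:IMPROVED} and the Sobolev inequality in $x$, the first and second $x$-derivatives of $\hat U$ are $O((1+t)^{-1})$. So is $\partial_t\hat U$. Averaging \eqref{E:SYSTEM} in $y$ gives
\[
\partial_t\hat U+A_1(\hat U)\partial_x\hat U=F,
\]
where $F$ is the average of $(A_1(\hat U)-A_1(U))\partial_xU-\sum_{j\geq2}A_j(U)\partial_jU$. By (3), and because $H^{N-1}$ is an algebra, $\|F\|_{H^2_x}\leq C\eps(1+t)^{-\kappa}$.

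Near $R(I)$ we use coordinates $(\lambda,z)$ on $\mathcal O$. Here $z\in\R^{n-1}$ consists of first integrals of the fastest eigenvector field of $A_1$ that vanish on $R(I)$. In these coordinates the eigenvector is $\partial_\lambda$, so $A_1$ is block triangular. The coordinates of $\hat U$ therefore satisfy
\begin{equation}\label{E:TRIANGULAR}
\partial_tz+\tilde A(\hat U)\partial_xz=\tilde F,\qquad \partial_t\lambda+\lambda\partial_x\lambda=f,\qquad |f|\leq C(|\partial_xz|+|F|),
\end{equation}
where $\tilde F$ obeys the same $H^2_x$ bound as $F$. The matrix $\tilde A$ represents the restriction of $A_1$ to the $M$-orthogonal complement of the eigenvector. It has a smooth symmetrizer $\tilde M$, and its eigenvalues are at most $w-c$.

For a large constant $K'$, let
\[
\mathsf E(t)=\sum_{k\leq2}\int e^{K'q}\langle\tilde M\partial_x^kz,\partial_x^kz\rangle\,dx .
\]
Differentiating the weight produces a term of at most $-cK'(1+t)^{-1}\mathsf E$. The derivatives of the coefficients contribute at most $C(1+t)^{-1}\mathsf E$, with $C$ independent of $K'$. The boundary term on the left is nonpositive, and $z=0$ for $q\geq q_1$. Hence
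\[
\mathsf E'\leq-\frac{cK'-C}{1+t}\,\mathsf E+C_{K'}\,\eps\,(1+t)^{-\kappa}\,\mathsf E^{1/2}.
\]
Choosing $cK'-C\geq2\kappa$, we obtain $\mathsf E^{1/2}\leq C\eps(1+t)^{1-\kappa}$. It follows that
\begin{equation}\label{E:ZDECAY}
|z|+|\partial_xz|+|f|\leq C\eps(1+t)^{1-\kappa}.
\end{equation}

By (1), $|\lambda-w|\leq C\eps$ and $\partial_x\lambda\approx(1+t)^{-1}$. So for each $\omega\in I_1$ there is a unique point $x=t\omega+X(t,\omega)$ at which $\lambda=\omega$. By \eqref{E:TRIANGULAR} and \eqref{E:ZDECAY},
\[
|\partial_tX|=|f|/\partial_x\lambda\leq C\eps(1+t)^{2-\kappa}.
\]
Since $\kappa>3$, $X(t,\cdot)$ converges uniformly to a continuous function $X$, with error at most $C\eps(1+t)^{3-\kappa}$. Also $|X(0,\cdot)-w_0^{-1}|\leq C\eps$. For small $\eps$, the points $t\omega+X(\omega)$ and $t\omega+X(t,\omega)$ both lie in $\{q\geq q_0+\sigma\}$. The values of $\hat U$ at these two points differ by at most $C\eps(1+t)^{2-\kappa}$. At the second point, $\hat U=R(\omega)+O(|z|)$. Combining this with \eqref{E:ZDECAY} and (3), we obtain (4).
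\end{proof}

\begin{remark}[\textbf{Centered waves}]
Suppose that $V_0$ vanishes for $x\geq q_1$. Then $U=\bar U$ on $\{q\geq q_1\}$, so the values of $w_0$ beyond $q_1$ are irrelevant. In particular, the theorem applies to the exact centered fan $R(x/t)$, perturbed at a positive time anywhere behind its head.
\end{remark}

\section{Stable Blowup of Compressive Waves at Low Regularity}

We now consider an ideal gas on $\R\times\T^{d-1}$:
\begin{equation}\label{E:EULER}
\partial_t\rho+\operatorname{div}(\rho v)=0,\qquad \partial_t(\rho v)+\operatorname{div}(\rho v\otimes v)+\nabla p=0,\qquad \partial_tS+v\cdot\nabla S=0,
\end{equation}
where $p=e^S\rho^\gamma$, $\gamma>1$, and $\nabla$ is now the spatial gradient. In this section $c$ denotes the sound speed. Along the curve $R$ we have $S=0$, $v_j=0$ for $j\geq2$, $w=v_1+c$ and $\rho\,dv_1=c\,d\rho$. The density is an increasing function of $w$.

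We replace \eqref{E:PROFILE} by the following assumptions. The function $w_0$ has bounded derivatives of all orders and takes values in a compact subset of the interior of $I$. Moreover, $w_0'\to0$ at $\pm\infty$ and $\min w_0'<0$. Let $q_*$ be the largest point at which this minimum is attained, and let $T_*=-1/w_0'(q_*)$.

\begin{theorem}[\textbf{Stable blowup}]\label{T:BLOWUP}
Let $s>d/2+1$ and $\eta>0$. There is $\epsilon>0$ such that if
\[
\|V_0\|_{H^s(\{x>q_*\})}+\|V_0\|_{L^\infty}\leq\epsilon,
\]
then \eqref{E:EULER} has no bounded $C^1$ solution with $\rho>0$ on the time interval $[0,T_*+\eta]$ with data $\bar U|_{t=0}+V_0$. Consequently, the lifespan of the $H^s$ solution tends to $T_*$ as $\|V_0\|_{H^s}\to0$.
\end{theorem}

\begin{proof}
The last claim follows from the first and from Cauchy stability on $[0,T_*-\eta]$. To prove the first, suppose that such a solution $U$ exists.

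\emph{Step 1: a conservation law whose flux has a sign.}
For $\zeta\in I$, let $v_\zeta$ and $c_\zeta$ be the values of $v_1$ and $c$ at $R(\zeta)$. Thus $\zeta=v_\zeta+c_\zeta$. Put
\[
J_\zeta=\rho\,(v_1-v_\zeta+c_\zeta),\qquad G_\zeta=v_1J_\zeta+p .
\]
By the conservation of mass and momentum, the $y$-averages satisfy $\partial_t\hat J_\zeta+\partial_x\hat G_\zeta=0$. Moreover,
\[
G_\zeta-\zeta J_\zeta=\rho\,(v_1-v_\zeta)^2+e^S\rho^\gamma-c_\zeta^2\rho .
\]
By convexity, the minimum of this expression over all states with $S\geq0$ is attained at $R(\zeta)$. The entropy is transported, so $S\geq-\epsilon$ everywhere. This lowers the minimum by at most $C\epsilon$. Writing $j(w)=J_\zeta(R(w))$ and $g(w)=G_\zeta(R(w))$, we conclude that everywhere
\begin{equation}\label{E:SIGN}
G_\zeta(U)-\zeta J_\zeta(U)\geq g(\zeta)-\zeta j(\zeta)-C\epsilon .
\end{equation}
Simple waves satisfy the conservation law, so $g'=wj'$ and hence $(g-wj)'=-j$. Also $j'(\zeta)=2c_\zeta\,d\rho/dw>0$.

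\emph{Step 2: the choice of a triangle.}
By Sard's theorem there is $t_1\in(T_*,T_*+\eta)$ such that $-1/t_1$ is a regular value of $w_0'$. Put $h(q)=q+t_1w_0(q)$, and let $q_1>q_*$ be the largest zero of $h'$. Then $h'>0$ on $(q_1,\infty)$, and $h$ has a strict local minimum at $q_1$. For $q_-<q_+$ near $q_1$, let $\zeta=(h(q_+)-q_-)/t_1$ and
\[
\mathcal I=\int_{q_-}^{q_+}\Big[j\big(w_0(q)\big)-j\Big(\frac{h(q_+)-q}{t_1}\Big)\Big]dq .
\]
Take first $q_+=q_1$, and take $q_-\in(q_*,q_1)$ close to $q_1$. The two arguments of $j$ are close to $\zeta$, and their difference is $(h(q)-h(q_1))/t_1>0$. Hence $\mathcal I>0$. We fix this $q_-$. By continuity, we can then fix $q_+>q_1$ so that $\mathcal I$ is still positive. Put $w_+=w_0(q_+)$. The lines $x=q_-+\zeta t$ and $x=q_++w_+t$ meet at time $t_1$.

\emph{Step 3: the solution on the right side of the triangle.}
Choose $q_1<q_2<q_3<q_+$. Choose a smooth function $\psi$ with values in $[0,1]$ that vanishes on a neighborhood of $(-\infty,q_1]$ and equals $1$ on $[q_2,\infty)$. Define $\tilde w_0$ by $\tilde w_0'=\psi w_0'$ and $\tilde w_0=w_0$ on $[q_2,\infty)$. For $q_2$ close to $q_1$, it takes values in the interior of $I$. Since $\inf(1+t_1\tilde w_0')>0$, the corresponding simple wave $\tilde U$ is smooth on $[0,t_1]$.

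By Cauchy stability, the data $\tilde U|_{t=0}+\psi V_0$ launch a solution $U^*$ on $[0,t_1]$ with $U^*=\tilde U+o(1)$ uniformly as $\epsilon\to0$. Consider the hypersurface on which the characteristic label of $\tilde U$ equals $q_2+(q_3-q_2)t/t_1$. It moves strictly faster than $\lambda(\tilde U)$, and hence faster than $\lambda(U^*)$ for small $\epsilon$. By local uniqueness, $U=U^*$ to its right. In particular, $U=R(w_+)+o(1)$ on the line $x=q_++w_+t$ for $0\leq t\leq t_1$.

\emph{Step 4: the contradiction.}
We integrate the averaged conservation law over the triangle:
\[
0=\int_{q_-}^{q_+}\hat J_\zeta\big|_{t=0}\,dx+\int_0^{t_1}(\hat G_\zeta-\zeta\hat J_\zeta)\big|_{\mathrm{left}}\,dt-\int_0^{t_1}(\hat G_\zeta-w_+\hat J_\zeta)\big|_{\mathrm{right}}\,dt .
\]
We use \eqref{E:SIGN} on the left side and Step 3 on the right side. Since $(g-wj)'=-j$, we obtain
\[
0\geq\int_{q_-}^{q_+}j(w_0(q))\,dq-t_1\int_{w_+}^{\zeta}j(w)\,dw-o(1)=\mathcal I-o(1).
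\]
The last equality is the substitution $w=(h(q_+)-q)/t_1$. For small $\epsilon$ this contradicts $\mathcal I>0$.
\end{proof}

\appendix

\section{The Euler Equations and Quasilinear Wave Equations}\label{A:EXAMPLES}

We verify the assumptions of Subsect.~\ref{SS:STRUCTURE} in three cases. We write $A(\xi)=\sum_{j\geq1}\xi_jA_j$, and $\eta$ denotes a nonzero vector orthogonal to $e_1$. Recall that (H1) holds along any compact integral curve on which the largest eigenvalue is simple and genuinely nonlinear.

\subsection{The compressible Euler equations}
Let $U=(\rho,v,S)$ with $\rho>0$, and let $p(\rho,S)$ be any equation of state with $c^2=p_\rho>0$. The system is symmetrizable, and
\[
A(\xi)(\dot\rho,\dot v,\dot S)=(v\cdot\xi)(\dot\rho,\dot v,\dot S)+\big(\rho\,\xi\cdot\dot v,\ \rho^{-1}(c^2\dot\rho+p_S\dot S)\,\xi,\ 0\big).
\]
The largest eigenvalue of $A_1$ is $v_1+c$. It is simple, with eigenvector $r_0=(\rho,ce_1,0)$. It is genuinely nonlinear wherever $\partial_\rho(\rho c)\neq0$. Finally, $A(\eta)r_0-(v\cdot\eta)r_0=(0,c^2\eta,0)$ is not a multiple of $r_0$, so (H2) holds. Theorem~\ref{T:MAIN} therefore applies to rarefaction waves of any strength that stay away from vacuum.

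\subsection{The equations $g^{\alpha\beta}(\partial\Phi)\partial_\alpha\partial_\beta\Phi=0$}
Let $g^{00}=-1$, and let $(g^{ij})$ be positive definite. For $U=\partial\Phi$ we use the system
\[
\partial_tU_0-2g^{0j}\partial_jU_0-g^{ij}\partial_iU_j=0,\qquad \partial_tU_j-\partial_jU_0=0 .
\]
It has the symmetrizer $\operatorname{diag}(1,(g^{ij}))$. The largest eigenvalue $\lambda$ of $A_1$ is positive and simple, with eigenvector $r_0=(-\lambda,e_1)$. The spatial part of $A(\eta)r_0$ is $\lambda\eta$, so (H2) holds. The spatial curl of $U$ is independent of $t$. Since the left boundary of $\Omega$ moves to the right, $U$ remains a gradient in $\Omega$.

\subsection{The equations $\square_{g(\Psi)}\Psi=0$}
Let $h^{\alpha\beta}=\sqrt{|\det g|}\,g^{\alpha\beta}$, with $h^{00}<0$ and $(h^{ij})$ positive definite. We introduce a vector $P$ and use the system
\[
h^{00}\partial_t\Psi+2h^{0j}\partial_j\Psi+\partial_iP^i=0,\qquad \partial_tP^i=h^{ij}\partial_j\Psi .
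\]
Differentiating the first equation in $t$ gives the wave equation, because $\partial_t(h^{0j}\partial_j\Psi)=\partial_j(h^{0j}\partial_t\Psi)$. The symmetrizer is $\operatorname{diag}(-h^{00},(h^{ij})^{-1})$. The largest eigenvalue $\lambda$ is positive and simple, with eigenvector $r_0=(\lambda,-h^{i1})$. The $P$-part of $A(\eta)r_0$ is $-\lambda h^{ij}\eta_j$. This is not parallel to $h^{i1}$, so (H2) holds. Consider a perturbation of $(\Psi,\partial_t\Psi)$ that is small in $H^{N+1}\times H^N$ and vanishes for large $x$. Integrating the first equation in $x$ from the right gives a perturbation of $P^1$ that is small in $H^N$ on $\{x\geq q_0\}$.

For both classes of wave equations, genuine nonlinearity at the zero state is the failure of the null condition in the direction $\partial_t+\partial_1$. This is the structural assumption made in \cite{SHLW}.

\begin{thebibliography}{99}
\bibitem{AS} L. Abbrescia and J. Speck, \emph{The emergence of the Cauchy horizon from the crease for 3D compressible Euler flow}, arXiv:2609.03101.
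\bibitem{ASY} L. Abbrescia, J. Speck and D. Yu, \emph{Two global stability theorems for small-data 3D compressible Euler solutions}, arXiv:2609.08158.
\bibitem{Ali89} S. Alinhac, \emph{Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels}, Comm. Partial Differential Equations 14 (1989).
\bibitem{Ali01} S. Alinhac, \emph{The null condition for quasilinear wave equations in two space dimensions I}, Invent. Math. 145 (2001).
\bibitem{BSV} T. Buckmaster, S. Shkoller and V. Vicol, \emph{Formation of point shocks for 3D compressible Euler}, Comm. Pure Appl. Math. 76 (2023).
\bibitem{CC} G.-Q. Chen and J. Chen, \emph{Stability of rarefaction waves and vacuum states for the multidimensional Euler equations}, J. Hyperbolic Differ. Equ. 4 (2007).
\bibitem{Chr} D. Christodoulou, \emph{The formation of shocks in 3-dimensional fluids}, EMS, 2007.
\bibitem{Daf} C. M. Dafermos, \emph{Hyperbolic conservation laws in continuum physics}, 4th ed., Springer, 2016.
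\bibitem{DR} M. Dafermos and I. Rodnianski, \emph{Lectures on black holes and linear waves}, Clay Math. Proc. 17 (2013).
\bibitem{FK} E. Feireisl and O. Kreml, \emph{Uniqueness of rarefaction waves in multidimensional compressible Euler system}, J. Hyperbolic Differ. Equ. 12 (2015).
\bibitem{Gra} M. Grassin, \emph{Global smooth solutions to Euler equations for a perfect gas}, Indiana Univ. Math. J. 47 (1998).
\bibitem{HH} H. He and Q. He, \emph{The extra vanishing structure and nonlinear stability of multi-dimensional rarefaction waves: the geometric weighted energy estimates}, arXiv:2603.05332.
\bibitem{JL1} J. Jia and T. Luo, \emph{Multi-dimensional structural stability of mixed Riemann configurations containing centered rarefaction waves and surfaces of discontinuities of gas dynamics}, arXiv:2603.14696.
\bibitem{JL2} J. Jia and T. Luo, \emph{Multi-dimensional centered rarefaction waves of gas dynamics with vacuum states}, arXiv:2610.18177.
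\bibitem{Kato} T. Kato, \emph{The Cauchy problem for quasi-linear symmetric hyperbolic systems}, Arch. Rational Mech. Anal. 58 (1975).
\bibitem{KWYY} S. Klainerman, Q. Wang, S. Yang and P. Yu, \emph{Inevitable shock formation for 3-D compressible Euler flows}, arXiv:2608.09843.
\bibitem{Lax} P. D. Lax, \emph{Development of singularities of solutions of nonlinear hyperbolic partial differential equations}, J. Math. Phys. 5 (1964).
\bibitem{LWW} L.-A. Li, T. Wang and Y. Wang, \emph{Stability of planar rarefaction wave to 3D full compressible Navier--Stokes equations}, Arch. Ration. Mech. Anal. 230 (2018).
\bibitem{LS1} J. Luk and J. Speck, \emph{Shock formation in solutions to the 2D compressible Euler equations in the presence of non-zero vorticity}, Invent. Math. 214 (2018).
\bibitem{LS2} J. Luk and J. Speck, \emph{The stability of simple plane-symmetric shock formation for 3D compressible Euler flow with vorticity and entropy}, Anal. PDE 17 (2024).
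\bibitem{LY} T.-W. Luo and P. Yu, \emph{On the stability of multi-dimensional rarefaction waves I, II}, Ann. of Math. 202 (2025).
\bibitem{Maj83} A. Majda, \emph{The existence of multidimensional shock fronts}, Mem. Amer. Math. Soc. 43 (1983).
\bibitem{Maj84} A. Majda, \emph{Compressible fluid flow and systems of conservation laws in several space variables}, Springer, 1984.
\bibitem{Ser} D. Serre, \emph{Solutions classiques globales des \'equations d'Euler pour un fluide parfait compressible}, Ann. Inst. Fourier 47 (1997).
\bibitem{SK} Y. Shizuta and S. Kawashima, \emph{Systems of equations of hyperbolic-parabolic type with applications to the discrete Boltzmann equation}, Hokkaido Math. J. 14 (1985).
\bibitem{SV} S. Shkoller and V. Vicol, \emph{The geometry of maximal development and shock formation for the Euler equations in multiple space dimensions}, Invent. Math. 237 (2024).
\bibitem{Sid} T. C. Sideris, \emph{Formation of singularities in three-dimensional compressible fluids}, Comm. Math. Phys. 101 (1985).
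\bibitem{SHLW} J. Speck, G. Holzegel, J. Luk and W. Wong, \emph{Stable shock formation for nearly simple outgoing plane symmetric waves}, Ann. PDE 2 (2016); arXiv:1601.01303.
\bibitem{Wang} Q. Wang, \emph{On global dynamics of 3-D irrotational compressible fluids}, preprint, 2024.
\bibitem{Xin} Z. Xin, \emph{Asymptotic stability of planar rarefaction waves for viscous conservation laws in several dimensions}, Trans. Amer. Math. Soc. 319 (1990).
\end{thebibliography}

\end{document}
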